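\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cO}{\mathcal O}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\sL}{\mathsf L}
\newcommand{\sM}{\mathsf M}
\newcommand{\bi}{\mathbf i}
\newcommand{\bn}{\mathbf n}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\CT}{CT}
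\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{A Kazhdan--Lusztig algorithm for quantum affine superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the $q$-characters of all finite-dimensional simple modules over a quantum loop superalgebra of arbitrary type, given in its current presentation. They are the values at $t=1$ of a Kazhdan--Lusztig basis whose transition coefficients are non-negative. The result extends to all simple modules with rational highest $\ell$-weight, to shifted algebras, and to super Yangians. The proof identifies a residue pairing on a shuffle algebra with the intersection form of a toric quiver variety.
\end{abstract}

\maketitle

\section{Introduction}
In this paper we solve the character problem for simple modules over quantum loop superalgebras, by an algorithm of Kazhdan--Lusztig type. The algorithm has the same form for every Lie superalgebra and every choice of Dynkin diagram.

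Let $\fg$ be $\mathfrak{gl}(m|n)$, $\mathfrak{osp}(m|2n)$, $D(2,1;\alpha)$, $F(4)$ or $G(3)$, with simple roots indexed by $I$. Let $U_q(L\fg)$ be its quantum loop superalgebra, defined by Drinfeld currents. A finite-dimensional simple module $L(\psi)$ is labelled by its highest $\ell$-weight $\psi=(\psi_i)_{i\in I}$, a tuple of rational functions. Its $q$-character $\chi_q(L(\psi))$ records the dimensions of the generalized eigenspaces of the Cartan currents. We allow the $\psi_i$ to be arbitrary non-zero rational functions. In general $L(\psi)$ is then a module over a shifted algebra.

The relations of $U_q(L\fg)$ define a quiver $\Gamma$ with vertex set $\Gamma_0=I\times\C^\times$, see \S~\ref{subsec:quiver}. Let $\mu(\psi)\in\Z\Gamma_0$ be the divisor of poles of $\psi$ minus its divisor of zeros. Each $\beta\in\N\Gamma_0$ gives a product $A^\beta$ of simple $\ell$-roots, and we write $\beta^\sharp=\mu(A^{-\beta})$. In \S~\ref{sec:toric} we attach to every $\mu\in\Z\Gamma_0$ a series
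\[
\sL(\mu)=\sum_{\gamma\in\N\Gamma_0}\ell_\gamma(\mu)\,x^\gamma,\qquad \ell_\gamma(\mu)\in\N[t^{\pm1}],\quad \ell_0(\mu)=1 .
\]
The series $\sL(v)$ with $v\in\Gamma_0$ are called \emph{prefundamental}. Up to a shift of the spectral parameter there are $|I|$ of them. The \emph{standard} series $\sM(\mu)$ is an explicit twisted product of prefundamental series, given by \eqref{eq:standard}. Our main result is proved in \S~\ref{sec:KL}.

\begin{thm}\label{thm:A}
\begin{enumerate}
\item For every $\psi$ we have $\chi_q(L(\psi))=\sum_\gamma \ell_\gamma(\mu(\psi))|_{t=1}\,[\psi A^{-\gamma}]$.
\item Each $\ell_\gamma(\mu)$ is invariant under $t\mapsto t^{-1}$.
\item There are polynomials $P_{\mu,\beta}\in t^{-1}\N[t^{-1}]$ such that
\[
\sM(\mu)=\sL(\mu)+\sum_{0\neq\beta\in\N\Gamma_0}P_{\mu,\beta}\;x^\beta\,\sL(\mu+\beta^\sharp).
\]
\end{enumerate}
Properties \textup{(2)} and \textup{(3)} determine all $\sL(\mu)$ and all $P_{\mu,\beta}$ from the prefundamental series.
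\end{thm}

The remaining input is supplied in \S~\ref{sec:prefund}.

\begin{thm}\label{thm:B}
The prefundamental series are computed from the quiver $\Gamma$ by the finite recursion \eqref{eq:rec0}--\eqref{eq:rec3}.
\end{thm}

In \S~\ref{sec:yangian} we show that both theorems hold for super Yangians. It follows that corresponding simple modules over a super Yangian and over a quantum loop superalgebra have equal characters.

For simply-laced Lie algebras, a Kazhdan--Lusztig algorithm for $q$-characters was found by Nakajima \cite{Na}, and Theorem~\ref{thm:A} is modelled on it. Hernandez \cite{He} conjectured an analogue for the other simple Lie algebras, which has been proved in the classical types \cite{FHOO,FQ}. For shifted algebras of even type, characters are obtained from Coulomb branches in \cite{KTWWY,VV}. These approaches use a copy of $\mathfrak{sl}_2$ at each node, which an isotropic odd node does not provide. Negu\c{t} \cite{Ne} described the simple modules of even type as quotients of shuffle algebras by residue conditions, and Proposition~\ref{prop:simple} below is a super version of his description. The recent preprint \cite{qt} defines $t$-analogues from that description and reduces their Kazhdan--Lusztig property to a conjecture.

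In the super case, the finite-dimensional simple modules over $U_q(L\mathfrak{sl}(m|n))$ were classified by H.~Zhang \cite{Z1}. In type $A$, characters are known for Kirillov--Reshetikhin, prefundamental and skew modules \cite{Z2,LM}, and for polynomial modules by Schur--Weyl duality \cite{KwL}. Super Yangians of type $A$ can also be studied through finite $W$-superalgebras \cite{Pe}. For other types there are classification results such as \cite{Mo}, and shuffle realizations of quantum loop superalgebras are studied in \cite{NT}. As far as we know, no character algorithm of Kazhdan--Lusztig type was available for a general finite-dimensional simple module over $U_q(L\mathfrak{gl}(m|n))$, or in the orthosymplectic and exceptional types.

We use only the relations that involve a Cartan current or a bracket $[e,f]$. The results therefore do not depend on the form of the Serre relations, and they apply to arbitrary structure functions of the shape \eqref{eq:g}. We do not address the comparison between the current and the Drinfeld--Jimbo presentations, for which see \cite{Ya,HSTY,XZ}.

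\section{The shuffle module}\label{sec:shuffle}
In this section we fix the class of algebras, and express their simple modules in terms of ideals of Laurent polynomials.

\subsection{Quantum loop superalgebras}
Fix a finite set $I$, a parity $p:I\to\{0,1\}$, and finite multisets $Q_{ij}=Q_{ji}$ of elements of $\C^\times\setminus\{1\}$. Put
\begin{equation}\label{eq:g}
g_{ij}(z,w)=\prod_{c\in Q_{ij}}\frac{cz-w}{z-cw},\qquad \zeta_{ij}(z,w)=\prod_{c\in Q_{ij}}(z-cw).
\end{equation}
Define signs $\eta_{ij}=(-1)^{|Q_{ij}|}$ and $\epsilon_{ij}=(-1)^{p(i)p(j)}\eta_{ij}$. Then
\begin{equation}\label{eq:ratio}
\eta_{ij}\,\zeta_{ij}(z,w)/\zeta_{ji}(w,z)=g_{ij}(z,w)^{-1}.
\end{equation}

Fix an integer $D\ge0$. The superalgebra $\widetilde U$ is generated by elements $e_i(h)$ and $f_i(h)$ of parity $p(i)$, linear in $h\in\C[w^{\pm1}]$, and by the coefficients of even series $\phi_i^\pm(z)\in z^{\pm D}\widetilde U[[z^{\mp1}]]$. These coefficients commute with each other, and the other relations are
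\begin{gather}
\phi^\pm_i(z)\,e_j(h)=e_j\big(g_{ij}(z,\cdot)h\big)\,\phi^\pm_i(z),\qquad
\phi^\pm_i(z)\,f_j(h)=f_j\big(g_{ij}(z,\cdot)^{-1}h\big)\,\phi^\pm_i(z),\label{eq:rel1}\\
e_i(h)f_j(h')-(-1)^{p(i)p(j)}f_j(h')e_i(h)=\delta_{ij}\CT\big(h(z)h'(z)(\phi_i^+(z)-\phi_i^-(z))\big).\label{eq:rel2}
\end{gather}
Here $g_{ij}$ and its inverse are expanded in $z^{\mp1}$, and $\CT$ is the constant term in $z$.

Let $\psi\in(\C(z)^\times)^I$, and take $D$ at least the order of each pole of the $\psi_i$ at $0$ and $\infty$. We consider $\N^I$-graded modules on which $f_i$ raises and $e_i$ lowers the $i$-th degree by one, and on which the $\phi_i^\pm$ preserve degrees. Such a module has \emph{highest $\ell$-weight} $\psi$ if it is generated by a vector $\mathbf 1\neq0$ of degree $0$ on which $\phi_i^+(z)$ and $\phi^-_i(z)$ act by the expansions of $\psi_i(z)$ at $\infty$ and at $0$.

By \eqref{eq:rel1} and \eqref{eq:rel2}, such a module is spanned by the $f$-monomials applied to $\mathbf 1$. Its largest proper graded submodule consists, in degree $\bn$, of the vectors killed by all $e$-monomials of degree $-\bn$. We denote the quotient by $L(\psi)$. It is simple. It depends only on $\psi$, since the relations determine the pairing between $e$-monomials and $f$-monomials.

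\begin{example}
Let $b_{ij}=(\alpha_i,\alpha_j)$ for the simple roots of $\fg$, and let $q$ be generic. Take $Q_{ij}=\{q^{b_{ij}}\}$ if $b_{ij}\ne0$, and $Q_{ij}=\emptyset$ otherwise. The one exception is an odd non-isotropic node, where $Q_{ii}=\{q^{2b_{ii}},q^{-b_{ii}}\}$, cf.\ \cite{XZ}. After rescaling the $e_i$, the Drinfeld currents of $U_q(L\fg)$ satisfy the relations of $\widetilde U$ with $D=0$.

As usual, we consider weight modules for a Cartan subalgebra on which the $\alpha_i$ are linearly independent. A simple highest $\ell$-weight module of $U_q(L\fg)$ is then the module $L(\psi)$ above. Extra Cartan currents, as for $\mathfrak{gl}(m|n)$, make no difference, because they normalize the span of the $e_i(h)$ and the span of the $f_i(h)$.

Every finite-dimensional simple module is of this form. Indeed, a highest weight space contains a common eigenvector $\mathbf 1$ of the Cartan currents, say with eigenvalues $\psi_i^\pm(z)$. We have $f_i(h)\mathbf 1=0$ for some $h\neq0$, so $h\psi_i^+=h\psi_i^-$ by \eqref{eq:rel2}. Hence $\psi_i^\pm$ are the two expansions of one rational function.
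\end{example}

\subsection{The quiver}\label{subsec:quiver}
The quiver $\Gamma$ has vertex set $\Gamma_0=I\times\C^\times$, and one arrow $(j,b)\to(i,b/c)$ for each $c\in Q_{ij}$. It has no loops. Let $a(u,v)$ be the number of arrows $u\to v$. Extend $a$ bilinearly to $\Z\Gamma_0$, and write $\mu\cdot\gamma$ for the scalar product in which $\Gamma_0$ is orthonormal. We regard $a(\beta,-)$ and $a(-,\beta)$ as elements of $\Z\Gamma_0$.

The coefficient of $(i,b)$ in $\mu(\psi)$ is $-\operatorname{ord}_{z=b}\psi_i$. The simple $\ell$-roots are $A_{(j,b)}=(g_{ij}(z,b))_{i\in I}$, and $A^\beta$ is defined multiplicatively. By \eqref{eq:g},
\[
\beta^\sharp=\mu(A^{-\beta})=a(\beta,-)-a(-,\beta).
\]

\subsection{The simple modules}
We let the $f_i$ act by shuffle multiplication and the $e_i$ by residues, as in the residue pairings of \cite{En,YZ,Ne}. For a rational function of $z$, let $\oint$ denote the constant term of its expansion at $\infty$ minus the constant term of its expansion at $0$.

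Let $\cV_n$ be the space of families $F=(F_\bi)_{\bi\in I^n}$ of Laurent polynomials in $z_1,\dots,z_n$ which are multiplied by $\epsilon_{i_ki_{k+1}}$ when the pairs $(i_k,z_k)$ and $(i_{k+1},z_{k+1})$ are exchanged. On $\cV=\bigoplus_{n\ge0}\cV_n$ define
\begin{align*}
(\phi_i^\pm(z)F)_\bi&=\psi_i(z)\prod_l g_{ii_l}(z,z_l)^{-1}\,F_\bi,\\
(f_i(h)F)_\bi&=\sum_{k:\,i_k=i}\Big(\prod_{l<k}\epsilon_{ii_l}\Big)\,h(z_k)\prod_{l\ne k}\zeta_{ii_l}(z_k,z_l)\;F_{\bi\setminus i_k}(z_1,\dots,\widehat{z_k},\dots),\\
(e_i(h)F)_\bi&=\oint h(z)\,\psi_i(z)\prod_l\frac{\eta_{ii_l}}{\zeta_{i_li}(z_l,z)}\;F_{(i,\bi)}(z,z_1,z_2,\dots).
\end{align*}

\begin{lemma}
These formulas make $\cV$ a $\widetilde U$-module.
\end{lemma}
\begin{proof}
The relations \eqref{eq:rel1} hold because $f_j$ adds one variable and $e_j$ removes one. For \eqref{eq:rel2}, expand $e_i(h)f_j(h')F$. The term in which $f_j$ adds the integration variable $z$ occurs only if $i=j$. By \eqref{eq:ratio} it equals $\oint hh'\psi_i\prod_lg_{ii_l}(z,z_l)^{-1}F$, which is the right hand side of \eqref{eq:rel2}. In the term in which $f_j$ adds $z_k$, the factor $\zeta_{ji}(z_k,z)$ cancels. These terms sum to $\epsilon_{ij}\eta_{ij}f_j(h')e_i(h)F$, and $\epsilon_{ij}\eta_{ij}=(-1)^{p(i)p(j)}$.
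\end{proof}

\begin{lemma}\label{lem:residue}
Let $R$ be a commutative ring.
\begin{enumerate}
\item If the highest and lowest coefficients of $E\in R[z^{\pm1}]$ are units, then $(h,h')\mapsto\oint hh'/E$ is a perfect pairing on the finite free $R$-module $R[z^{\pm1}]/(E)$.
\item If the highest coefficient of $E\in R[z]$ is a unit, then the same holds for $R[z]/(E)$, with $\oint$ replaced by the coefficient of $z^{-1}$ in the expansion at $\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1) we may assume that $E$ is a monic polynomial of degree $m$ whose constant term is a unit, and that $m>0$. Then $\oint z^k/E$ is $0$ for $0<k<m$ and is $1$ for $k=m$. So the pairing between the bases $1,\dots,z^{m-1}$ and $z^m,\dots,z$ is unitriangular. The proof of (2) is the same.
\end{proof}

Write $\psi_i=\theta_i^-/\theta_i^+$ with Laurent polynomials $\theta_i^\pm$. Fix a degree $\bn\in\N^I$ and a word $\bi\in I^n$ of degree $\bn$. Put $\cO=\C[z_1^{\pm1},\dots,z_n^{\pm1}]$. The stabilizer $\fS_\bn=\prod_i\fS_{n_i}$ of $\bi$ acts on $\cO$. Let $\epsilon$ be the character of $\fS_\bn$ with value $\epsilon_{ii}$ on the transpositions of $\fS_{n_i}$. A superscript $\epsilon$ denotes the corresponding isotypic part. The map $F\mapsto F_\bi$ identifies the degree $\bn$ part of $\cV$ with $\cO^\epsilon$.

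For a total order $\sigma$ on $\{1,\dots,n\}$, set
\[
C_\sigma=\prod_k\theta^-_{i_k}(z_k)\prod_{l<_\sigma k}\zeta_{i_ki_l}(z_k,z_l),\qquad
E_{\sigma,k}=\theta^+_{i_k}(z_k)\prod_{l:\,l<_\sigma k}\zeta_{i_li_k}(z_l,z_k).
\]
Let $\cI\subset\cO$ be the ideal generated by all the $C_\sigma$, and let $\cJ_\sigma=(E_{\sigma,1},\dots,E_{\sigma,n})$.

\begin{prop}\label{prop:simple}
We have $L(\psi)_\bn\cong\cQ^\epsilon$, where $\cQ=\cI/(\cI\cap\bigcap_\sigma\cJ_\sigma)$ is finite-dimensional. The currents $\phi_i^\pm(z)$ act on $\cQ^\epsilon$ by multiplication by $\psi_i(z)\prod_lg_{ii_l}(z,z_l)^{-1}$.
\end{prop}
\begin{proof}
The vector $1\in\cV_0$ generates a module of highest $\ell$-weight $\psi$. Apply to it an $f$-monomial which adds the variables in increasing $\sigma$-order. Up to sign, the result is the $\epsilon$-symmetrization of $\prod_kh_k(z_k)\prod_{l<_\sigma k}\zeta_{i_ki_l}(z_k,z_l)$. Hence multiplication by $\theta=\prod_k\theta^-_{i_k}(z_k)$ identifies the degree $\bn$ part of this module with $\cI^\epsilon$.

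An $e$-monomial which removes the variables in decreasing $\sigma$-order sends $F$ to
\[
\pm\oint\cdots\oint \frac{\theta F_\bi\prod_kh_k(z_k)}{E_{\sigma,1}\cdots E_{\sigma,n}} .
\]
The element $E_{\sigma,k}$ involves only $z_k$ and the $\sigma$-smaller variables, and its extreme coefficients in $z_k$ are units. Apply Lemma~\ref{lem:residue}(1) once for each variable. It shows that $\cO/\cJ_\sigma$ is finite-dimensional, and that the displayed number vanishes for all $h_k$ if and only if $\theta F_\bi\in\cJ_\sigma$. The proposition now follows from the definition of $L(\psi)$.
\end{proof}

\section{Toric quiver varieties}\label{sec:toric}
In this section we identify the local pieces of $\cQ$ with images of intersection forms, and define the series $\sL(\mu)$. The varieties involved are the framed moduli spaces of \cite{ER} with all dimensions equal to one. Passing to a torus quotient and taking an isotypic part for the Weyl group is the method of \cite{ES}. Cohomology has complex coefficients.

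\subsection{The intersection form}
A \emph{graph} $G$ is a finite directed multigraph. Unless stated otherwise it has a distinguished vertex $0$, the root, which automorphisms must fix. Let $N$ be the set of the other vertices, let $\Omega$ be the set of arrows, and put $d(G)=|\Omega|-|N|$.

The torus $T=(\C^\times)^N$ acts on $\C^\Omega$. An element $\lambda$ multiplies the coordinate $y_\omega$ of an arrow $\omega:k\to l$ by $\lambda_l\lambda_k^{-1}$, where $\lambda_0=1$. A point $y$ is \emph{stable} if every vertex can be reached from the root along arrows with $y_\omega\ne0$. Define
\[
X(G)=\{\text{stable points}\}/T,\qquad Y(G)=\operatorname{Spec}\C[\C^\Omega]^T .
\]
The action on stable points is free, so $X(G)$ is empty or smooth of dimension $d(G)$. The natural map $\pi:X(G)\to Y(G)$ is projective \cite{Ki}. The coordinate ring of $Y(G)$ is generated by the products along oriented cycles, so $Y(G)$ does not depend on the root.

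Scaling all arrows contracts $Y(G)$ to its origin $o$. Therefore
\begin{equation}\label{eq:contract}
H^*(Y(G),\cF)=H^*(\cF_o)
\end{equation}
for every constructible complex $\cF$ which is equivariant for this scaling. In particular $H^*(X(G))=H^*(Z)$, where $Z=\pi^{-1}(o)$. We study the graded $\Aut(G)$-module
\[
K(G)=\im\big(H^*_Z(X(G))\to H^*(Z)\big).
\]
Since $H^j_Z(X(G))=H_{2d(G)-j}(Z)$, this is the quotient of $H_*(Z)$ by the radical of the intersection form. Thus $K^j(G)$ is dual to $K^{2d(G)-j}(G)$. These representations are defined over $\mathbb Q$, so
\begin{equation}\label{eq:duality}
K^j(G)\cong K^{2d(G)-j}(G)\quad\text{as $\Aut(G)$-modules.}
\end{equation}

For $k\in N$ let $\xi_k\in H^2(X(G))$ be the class of the $k$-th tautological line bundle, and put $\xi_0=0$. For $\omega:k\to l$, the coordinate $y_\omega$ is a section of a line bundle of class $\xi_\omega=\xi_l-\xi_k$. Extend each total order $\sigma$ on $N$ by making $0$ minimal. Call $\omega:k\to l$ \emph{forward} if $k<_\sigma l$, and \emph{backward} otherwise. In the polynomial ring $\C[\xi]=\C[\xi_k:k\in N]$ put
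\[
c_\sigma=\prod_{\omega\text{ backward}}\xi_\omega,\qquad
J_\sigma=\Big(\prod_{\omega\text{ forward, ending at }k}\xi_\omega\ :\ k\in N\Big).
\]
Let $I_G$ be the ideal generated by all the $c_\sigma$.

\begin{lemma}\label{lem:K}
The cohomology of $X(G)$ lies in even degrees, and $K(G)\cong I_G/(I_G\cap\bigcap_\sigma J_\sigma)$ as graded $\Aut(G)$-modules. In particular, an automorphism which fixes all vertices acts trivially on $K(G)$.
\end{lemma}
\begin{proof}
Let $Z_\sigma\subset X(G)$ be the locus where the backward arrows vanish. It is cut out transversally, so its class is $c_\sigma$. On this locus, stability means that each $k\in N$ receives a non-zero forward arrow. Hence $Z_\sigma$ is empty or is a tower of projective bundles, and in both cases $H^*(Z_\sigma)=\C[\xi]/J_\sigma$.

A stable point lies over $o$ exactly when its non-zero arrows contain no oriented cycle. In that case none of them ends at the root. Therefore $Z=\bigcup_\sigma Z_\sigma$.

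Since $Z$ is proper and $X(G)$ is smooth, $H^j(Z)=H^j(X(G))$ is pure of weight $j$. By \cite[8.2.5]{De}, the kernel of $H^j(Z)\to\bigoplus_\sigma H^j(Z_\sigma)$ is the part of weight less than $j$. So this map is injective, which proves the first assertion. Dually, $\bigoplus_\sigma H_*(Z_\sigma)\to H_*(Z)$ is surjective. Thus $K(G)$ is the image of the composite
\[
\bigoplus_\sigma H^*(Z_\sigma)\longrightarrow H^*(X(G))\longrightarrow\bigoplus_\sigma H^*(Z_\sigma)
\]
of the Gysin and restriction maps. By the projection formula, the Gysin map of $Z_\sigma$ sends a polynomial $h$ to $hc_\sigma$.
\end{proof}

\subsection{Relation with the simple modules}
Let $\gamma,\nu^+,\nu^-\in\N\Gamma_0$. Write $\gamma=\sum_{k\in N}v_k$ with $v_k\in\Gamma_0$, and put $|\gamma|=|N|$. The graph $G(\gamma;\nu^+,\nu^-)$ has vertex set $N\sqcup\{0\}$. For $k,l\in N$ it has
\[
a(v_k,v_l)\text{ arrows }k\to l,\qquad \nu^+\cdot v_k\text{ arrows }0\to k,\qquad \nu^-\cdot v_k\text{ arrows }k\to0 .
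\]
The group $\fS_\gamma$ of permutations of $N$ preserving $k\mapsto v_k$ acts on this graph. We again write $\epsilon$ for its character with value $\epsilon_{ii}$ on each transposition of two elements with $v_k=v_l\in\{i\}\times\C^\times$. For $G=G(\gamma;\nu^+,\nu^-)$ and $\mu=\nu^+-\nu^-$, define
\begin{equation}\label{eq:ell}
\ell_\gamma(\mu)=\sum_j\dim K^j(G)^\epsilon\;t^{\,j-d(G)} .
\end{equation}

\begin{lemma}\label{lem:indep}
The right hand side of \eqref{eq:ell} depends only on $\gamma$ and $\mu$.
\end{lemma}
\begin{proof}
We have $I_G=\prod_k\xi_k^{\nu^-\cdot v_k}\,I'$, where the ideal $I'$ does not depend on $\nu^\pm$. By Lemma~\ref{lem:residue}(2), an element $h\in I'$ maps to zero in $K(G)$ if and only if, for all $\sigma$ and all $h'\in\C[\xi]$, the iterated residue of
\[
hh'\prod_k\xi_k^{-\mu\cdot v_k}\prod_\omega\xi_\omega^{-1}
\]
in decreasing $\sigma$-order vanishes. Here $\omega$ runs over the forward arrows between elements of $N$. This condition involves only $\mu$. The map $I'\to K(G)$ raises degrees by $2\nu^-\cdot\gamma$, and
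$2\nu^-\cdot\gamma-d(G)=|\gamma|-a(\gamma,\gamma)-\mu\cdot\gamma$.
\end{proof}

\begin{prop}\label{prop:char}
There is a decomposition $L(\psi)=\bigoplus_{\gamma\in\N\Gamma_0}L(\psi)_\gamma$ such that the Cartan currents have the single generalized eigenvalue $\psi A^{-\gamma}$ on $L(\psi)_\gamma$, and $\dim L(\psi)_\gamma=\ell_\gamma(\mu(\psi))|_{t=1}$.
\end{prop}
\begin{proof}
The finite-dimensional $\cO$-module $\cQ$ of Proposition~\ref{prop:simple} is the sum of its localizations $\cQ_b$ at the points $b\in(\C^\times)^n$. The $\fS_\bn$-orbit of $b$ is determined by $\gamma=\sum_k(i_k,b_k)$, and the stabilizer of $b$ is $\fS_\gamma$. Hence $\cQ^\epsilon$ is a sum of spaces $L(\psi)_\gamma\cong\cQ_b^\epsilon$, one for each orbit. The eigenvalue of the Cartan currents is obtained by setting $z_k=b_k$.

Let $\nu^\pm\in\N\Gamma_0$ be the divisor of zeros of $(\theta_i^\pm)_{i\in I}$ in $\C^\times$, and put $G=G(\gamma;\nu^+,\nu^-)$. Identify the completion of $\cO$ at $b$ with $\C[[\xi]]$ by $z_k=b_k\exp(\xi_k)$. This is $\fS_\gamma$-equivariant. A factor $z_k-cz_l$ of $\zeta_{i_ki_l}(z_k,z_l)$ becomes a unit unless $b_l=b_k/c$. In that case it corresponds to an arrow $\omega:k\to l$, and it becomes a unit times $\xi_\omega$. Similarly, $\theta^\pm_{i_k}(z_k)$ becomes a unit times $\xi_k^{\nu^\pm\cdot v_k}$.

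So $\cI$ and $\cJ_\sigma$ have the same completions as $I_G$ and $J_\sigma$. Lemma~\ref{lem:K} gives $\cQ_b\cong K(G)$ as $\fS_\gamma$-modules.
\end{proof}

\subsection{The decomposition theorem}
We normalize intersection complexes to lie in degree $0$ at the generic point. For a constructible complex $\cF$ on $Y(G)$ and the inclusion $\iota$ of $o$, put
\[
m(\cF)=\im\big(H^*(\iota^!\cF)\to H^*(\iota^*\cF)\big).
\]
The functor $m$ is additive, and it takes external products to tensor products. It kills an intersection complex whose support has dimension $r>0$, because the stalk lies in degrees less than $r$ and the costalk in degrees greater than $r$. So for a semisimple complex, $m$ is the multiplicity space of the skyscraper sheaf at $o$, cf.\ \cite{CM}. By base change, $K(G)=m(R\pi_*\C)$.

Call a partition $\Pi$ of $N\sqcup\{0\}$ \emph{admissible} if each block $B$ induces a strongly connected subgraph $G[B]$. Singletons are allowed. Let $G/\Pi$ be the graph obtained by deleting the arrows inside the blocks and contracting each block to a vertex. Setting the arrows between different blocks to zero defines a closed subvariety $Y_\Pi=\prod_{B\in\Pi}Y(G[B])$ of $Y(G)$.

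The next statement is an equivariant instance of the decomposition theorem for toric maps \cite{St,CMM}.

\begin{prop}\label{prop:dec}
There is an $\Aut(G)$-equivariant isomorphism
\[
R\pi_*\C_{X(G)}\cong\bigoplus_{\Pi\text{ admissible}}\IC(Y_\Pi)\otimes K(G/\Pi).
\]
\end{prop}
\begin{proof}
By \cite{BBD}, $R\pi_*\C$ is the sum of its shifted perverse cohomology sheaves, and these are semisimple. The splitting can be made equivariant by averaging over the finite group $\Aut(G)$. The further decomposition by supports is canonical. The supports are closures of $(\C^\times)^\Omega$-orbits.

A $T$-orbit in $\C^\Omega$ is closed exactly when its set $F$ of non-zero arrows is a union of oriented cycles. These sets $F$ therefore index the $(\C^\times)^\Omega$-orbits $O_F$ in $Y(G)$. Fix such an $F$. Its connected components are strongly connected, so they form an admissible partition $\Pi$. Let $G'$ be obtained from $G$ by contracting the blocks of $\Pi$ and keeping all arrows of $\Omega\setminus F$, some of which may become loops.

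The locus where $y_\omega\ne0$ for all $\omega\in F$ is the non-vanishing locus of an invariant monomial. So it defines an open subset of $Y(G)$. On this locus, use $T$ to set $y_\omega=1$ on a spanning forest of $F$. The remaining torus is that of $G'$. Stability for $G$ becomes stability for $G'$, since the components of $F$ are strongly connected. Over the open subset, $\pi$ is thus the product map
\[
O_F\times X(G')\longrightarrow O_F\times Y(G').
\]
Consequently the summand with support $\overline{O_F}$ is $\IC(\overline{O_F})\otimes K(G')$. This identification is equivariant for the stabilizer of $F$, which preserves the slice $\{y_\omega=1\text{ for all }\omega\in F\}$.

If $G'$ has a loop, then $X(G')$ and $Y(G')$ split off a common factor $\C$, so $K(G')=0$. Otherwise $F$ consists of all arrows inside the blocks of $\Pi$. Then $G'=G/\Pi$ and $\overline{O_F}=Y_\Pi$.
\end{proof}

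\section{The Kazhdan--Lusztig algorithm}\label{sec:KL}
In this section we define the standard series and prove Theorem~\ref{thm:A}.

\subsection{The standard series}
Write $\mu=\mu^+-\mu^-$, where $\mu^\pm\in\N\Gamma_0$ have disjoint supports. Write $\mu^+=u_1+\dots+u_r$ with $u_k\in\Gamma_0$. Define
\begin{equation}\label{eq:standard}
\sM(\mu)=\sum_{\gamma_1,\dots,\gamma_r\in\N\Gamma_0}t^{\,\kappa}\,\prod_{k=1}^r\ell_{\gamma_k}(u_k)\,x^{\gamma_k},
\end{equation}
where
\[
\kappa=\sum_{k<l}\big(u_k\cdot\gamma_l-u_l\cdot\gamma_k+\gamma_k^\sharp\cdot\gamma_l\big)-\sum_k\mu^-\cdot\gamma_k .
\]
At $t=1$ this is the product of the normalized $q$-characters of prefundamental modules, one for each pole. The zeros correspond to one-dimensional modules and contribute only a power of $t$. Lemma~\ref{lem:poles} shows that $\sM(\mu)$ does not depend on the order of the $u_k$.

\subsection{Proof of Theorem~\ref{thm:A}}
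We treat the poles and the zeros in two separate lemmas.

\begin{lemma}\label{lem:poles}
For $\nu_1,\nu_2\in\N\Gamma_0$ we have
\[
\ell_\gamma(\nu_1+\nu_2)=\sum_{\gamma_1+\gamma_2=\gamma}t^{\,\nu_1\cdot\gamma_2-\nu_2\cdot\gamma_1+\gamma_1^\sharp\cdot\gamma_2}\;\ell_{\gamma_1}(\nu_1)\,\ell_{\gamma_2}(\nu_2).
\]
\end{lemma}
\begin{proof}
Let $G=G(\gamma;\nu_1+\nu_2,0)$. Divide the arrows leaving the root into two kinds, according to $\nu_1$ and $\nu_2$. For a stable point, let $N_1\subset N$ be the set of vertices reached by non-zero paths which begin with an arrow of the first kind. Put $N_2=N\setminus N_1$, $\gamma_j=\sum_{k\in N_j}v_k$ and $G_j=G(\gamma_j;\nu_j,0)$.

This stratifies $X(G)$ by the value of $N_1$. On a stratum, the arrows from $N_1$ to $N_2$ vanish, and so do the arrows of the first kind ending in $N_2$. The restrictions to $G_1$ and $G_2$ are stable, and the remaining arrows are arbitrary. The stratum is therefore smooth of codimension $c$, and it is a vector bundle of rank $c'$ over $X(G_1)\times X(G_2)$, where
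\[
c=\nu_1\cdot\gamma_2+a(\gamma_1,\gamma_2),\qquad c'=\nu_2\cdot\gamma_1+a(\gamma_2,\gamma_1).
\]
No non-zero oriented cycle meets both $N_1$ and $N_2$. So on the stratum $\pi$ is the bundle projection followed by
\[
\pi_1\times\pi_2:X(G_1)\times X(G_2)\to Y(G_1)\times Y(G_2)\subset Y(G).
\]

The loci $|N_1|\ge j$ are open and $\fS_\gamma$-stable. Their Gysin triangles exhibit $R\pi_*\C$ as an iterated extension of the complexes
\[
(R\pi_{1*}\C\boxtimes R\pi_{2*}\C)[-2c](-c).
\]
Each of these underlies a pure complex of Hodge modules of weight $0$, since the $X(G_j)$ are smooth and the $\pi_j$ are projective \cite{Sa}. The connecting maps in perverse cohomology join pure objects of different weights, so they vanish. Comparing multiplicities of the skyscraper sheaf at $o$ gives an isomorphism of $\fS_\gamma$-modules
\[
K(G)\cong\bigoplus_{N=N_1\sqcup N_2}K(G_1)\otimes K(G_2)[-2c].
\]
The terms with given $\gamma_1$ form a module induced from $\fS_{\gamma_1}\times\fS_{\gamma_2}$. Take $\epsilon$-isotypic parts. Since $d(G)=d(G_1)+d(G_2)+c+c'$, the resulting power of $t$ is $c-c'$, as claimed.
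\end{proof}

\begin{lemma}\label{lem:zeros}
There are polynomials $P_{\mu,\beta}$, with $P_{\mu,0}=1$ and $P_{\mu,\beta}\in t^{-1}\N[t^{-1}]$ for $\beta\neq0$, such that for all $\gamma$
\[
t^{-\mu^-\cdot\gamma}\,\ell_\gamma(\mu^+)=\sum_{0\le\beta\le\gamma}P_{\mu,\beta}\;\ell_{\gamma-\beta}(\mu+\beta^\sharp).
\]
\end{lemma}
\begin{proof}
For a graph $H$, let $H^+$ be obtained by deleting the arrows which end at the root. Let $\rho_H:Y(H)\to Y(H^+)$ be the map which forgets them. Put
\[
P(H)=m\big(R\rho_{H*}\IC(Y(H))\big)
\]
if $H$ is strongly connected, and $P(H)=0$ otherwise.

Suppose that $H$ is strongly connected and has at least two vertices. Then $\dim Y(H)=d(H)>0$. Applying \eqref{eq:contract} on $Y(H^+)$ and on $Y(H)$, we see that $P(H)$ is a subspace of the stalk of $\IC(Y(H))$ at $o$. So $P(H)$ lies in degrees less than $d(H)$. Therefore the polynomials
\[
P_{\mu,\beta}=\sum_j\dim P^j(H)^\epsilon\;t^{\,j-d(H)},\qquad H=G(\beta;\mu^+,\mu^-),
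\]
have the required form.

Now let $G=G(\gamma;\mu^+,\mu^-)$. Arrows ending at the root play no role in stability, so $X(G)$ is a vector bundle over $X(G^+)$. Hence $R\rho_{G*}R\pi_*\C_{X(G)}$ is the direct image of $\C_{X(G^+)}$ on $Y(G^+)$. Proposition~\ref{prop:dec} gives
\[
K(G^+)\cong\bigoplus_{\Pi}m\big(R\rho_{G*}\IC(Y_\Pi)\big)\otimes K(G/\Pi).
\]
Let $S\sqcup\{0\}$ be the block of $\Pi$ containing the root, and let $G_S$ be the subgraph it induces. On $Y_\Pi$, the map $\rho_G$ is the product of $\rho_{G_S}$ with the identity maps of the other factors $Y(G[B])$, followed by a closed embedding. If one of these other blocks $B$ is not a singleton, then $\dim Y(G[B])>0$, and $m$ kills the term. We are left with
\begin{equation}\label{eq:KLgeom}
K(G^+)\cong\bigoplus_{S\subset N}P(G_S)\otimes K(G/S),
\end{equation}
where $G/S$ is the contraction along the partition whose blocks are $S\sqcup\{0\}$ and singletons.

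Put $\beta=\sum_{k\in S}v_k$. Then
\[
G_S=G(\beta;\mu^+,\mu^-),\qquad G/S=G\big(\gamma-\beta;\ \mu^++a(\beta,-),\ \mu^-+a(-,\beta)\big).
\]
The stabilizer of $S$ is $\fS_\beta\times\fS_{\gamma-\beta}$. The first factor acts trivially on $K(G/S)$ by Lemma~\ref{lem:K}, and the second acts trivially on $P(G_S)$. Moreover
\[
d(G_S)+d(G/S)=d(G)=d(G^+)+\mu^-\cdot\gamma .
\]
The lemma follows by taking $\epsilon$-isotypic parts in \eqref{eq:KLgeom} and applying Lemma~\ref{lem:indep} to $G/S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Part (1) is Proposition~\ref{prop:char}, and part (2) follows from \eqref{eq:duality}. Let $M_\gamma(\mu)$ be the coefficient of $x^\gamma$ in $\sM(\mu)$. Repeated use of Lemma~\ref{lem:poles} gives $M_\gamma(\mu)=t^{-\mu^-\cdot\gamma}\ell_\gamma(\mu^+)$. When $\mu^+=0$ and $\gamma\ne0$, both sides vanish because there are no stable points. Part (3) is now Lemma~\ref{lem:zeros}.

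For the last assertion, rewrite the coefficient of $x^\gamma$ in (3), for $\gamma\neq0$, as
\begin{equation}\label{eq:algorithm}
\ell_\gamma(\mu)+P_{\mu,\gamma}=M_\gamma(\mu)-\sum_{0<\beta<\gamma}P_{\mu,\beta}\;\ell_{\gamma-\beta}(\mu+\beta^\sharp).
\end{equation}
We use induction on $|\gamma|$, for all $\mu$ at once, so the right hand side is known. A Laurent polynomial is in exactly one way the sum of a polynomial invariant under $t\mapsto t^{-1}$ and an element of $t^{-1}\Z[t^{-1}]$. This determines both terms on the left.
\end{proof}

\begin{remark}
For given $\mu$ and $n$, only finitely many $\gamma$ with $|\gamma|=n$ admit stable points. If $\ell_\gamma(\mu(\psi))=0$ for all of them, then $L(\psi)$ vanishes in all total degrees $\ge n$, since it is spanned by $f$-monomials. So for a finite-dimensional module the algorithm stops, and returns the whole $q$-character.
\end{remark}

\section{The prefundamental series}\label{sec:prefund}
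In this section we prove Theorem~\ref{thm:B} and work out an example. The recursion is an equivariant form of the one which defines Stanley's local $h$-polynomials \cite{St}.

\subsection{The recursion}
Let $G$ be a graph with no loops and no arrows ending at the root, and let $\tau\in\Aut(G)$. Let $H$ be a strongly connected graph with no loops and no root, and let $\tau'\in\Aut(H)$. Put
\begin{gather*}
\mathsf h_{G,\tau}(s)=\sum_j\tr\big(\tau,H^{2j}(X(G))\big)s^j,\qquad
\mathsf k_{G,\tau}(s)=\sum_j\tr\big(\tau,K^{2j}(G)\big)s^j,\\
\mathsf g_{H,\tau'}(s)=\sum_j\tr\big(\tau',IH^{2j}(Y(H))\big)s^j .
\end{gather*}
All three equal $1$ for a graph with one vertex. By \eqref{eq:ell}, for $v\in\Gamma_0$ and $G=G(\gamma;v,0)$,
\begin{equation}\label{eq:rec0}
\ell_\gamma(v)=\frac{t^{-d(G)}}{|\fS_\gamma|}\sum_{\tau\in\fS_\gamma}\epsilon(\tau)\,\mathsf k_{G,\tau}(t^2).
\end{equation}

For $S\subset N$, let $c(S)$ be the number of arrows from $S\sqcup\{0\}$ to $N\setminus S$. For an orbit $O$ of $\tau$ on the blocks of a partition, let $H_O$ be the subgraph induced by one block in $O$. Finally, let $\widehat H$ be obtained from $H$ by adding a root with one arrow to each vertex.

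\begin{prop}\label{prop:rec}
We have
\begin{gather}
\sum_{S\subset N,\ \tau S=S}s^{c(S)}\det\big(1-s\tau\,|\,\C^S\big)\,\mathsf h_{G_S,\tau}(s)=1,\label{eq:rec1}\\
\mathsf h_{G,\tau}(s)=\sum_{\Pi\text{ admissible},\ \tau\Pi=\Pi}\mathsf k_{G/\Pi,\tau}(s)\prod_{O\in\Pi/\langle\tau\rangle}\mathsf g_{H_O,\tau^{|O|}}(s^{|O|}).\label{eq:rec2}
\end{gather}
Suppose that $H$ has $n\ge2$ vertices and $\delta+n-1$ arrows. Let $R(s)$ be $\mathsf h_{\widehat H,\tau'}(s)$ minus those terms of \eqref{eq:rec2} for $(\widehat H,\tau')$ in which $\Pi$ has more than $2$ and fewer than $n+1$ blocks. Then
\begin{equation}\label{eq:rec3}
\mathsf g_{H,\tau'}(s)=\text{the part of degree less than $\delta/2$ of }\ \frac{R(s)-s^{\delta+n-1}R(s^{-1})}{1+s+\dots+s^{n-1}} .
\end{equation}
\end{prop}
\begin{proof}
Stratify $\C^\Omega$ by the set $S$ of vertices in $N$ which can be reached from the root. The stratum of $S$ has codimension $c(S)$, and it is the product of the stable locus of $G_S$ with a vector space. Its $T$-equivariant cohomology is $H^*(X(G_S))\otimes\C[\xi_k:k\in N\setminus S]$, which lies in even degrees. So the Gysin sequences break into short exact sequences. Compute the graded trace of $\tau$ on $H^*_T(\C^\Omega)=\C[\xi]$ from this stratification, and multiply by $\det(1-s\tau\,|\,\C^N)$. This gives \eqref{eq:rec1}.

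Taking global cohomology in Proposition~\ref{prop:dec} gives
\[
H^*(X(G))\cong\bigoplus_\Pi K(G/\Pi)\otimes\bigotimes_{B\in\Pi}IH^*(Y(G[B])).
\]
For $G=\widehat H$ there is one admissible partition with two blocks, and for it $X(G/\Pi)=\mathbb P^{n-1}$. Hence $IH^*(Y(H))$ is a summand of $H^*(X(\widehat H))$, and it lies in even degrees. So no signs arise when $\tau$ permutes the tensor factors, and taking traces gives \eqref{eq:rec2}.

For $\widehat H$, formula \eqref{eq:rec2} reads
\[
R(s)=\mathsf k_{\widehat H,\tau'}(s)+(1+s+\dots+s^{n-1})\,\mathsf g_{H,\tau'}(s).
\]
We have $d(\widehat H)=\delta+n-1$. By \eqref{eq:duality}, the fraction in \eqref{eq:rec3} therefore equals $\mathsf g_{H,\tau'}(s)-s^\delta\mathsf g_{H,\tau'}(s^{-1})$. Finally $\dim Y(H)=\delta>0$, so $\deg\mathsf g_{H,\tau'}<\delta/2$ by \eqref{eq:contract}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Formula \eqref{eq:rec1} determines $\mathsf h$ by induction on $|N|$. Suppose that $\mathsf k$ is known when $|N|<n$, and that $\mathsf g$ is known for graphs with fewer than $n$ vertices. Then \eqref{eq:rec3} gives $\mathsf g$ for graphs with $n$ vertices. If $|N|=n$, the only unknown term left in \eqref{eq:rec2} is that of the partition into singletons, which is $\mathsf k_{G,\tau}$. Now apply \eqref{eq:rec0}.
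\end{proof}

\subsection{An example}
Let $\fg=\mathfrak{sl}(2|1)$, with node $1$ even and node $2$ odd. Then $Q_{11}=\{q^2\}$, $Q_{12}=\{q^{-1}\}$, $Q_{22}=\emptyset$, and $\epsilon$ is the sign character. Put $u=(2,1)$, $v=(1,q)$, $w=(2,q^2)$ and $\beta=u+v+w$. The quiver contains the path $u\to v\to w$, and $\beta^\sharp=w-u$. One finds
\[
\sL(u)=1+x^u+x^{u+v}+x^\beta .
\]
For these four terms the variety $X$ is a point. Other terms vanish for two kinds of reasons. For $\gamma=2u+v$ we get $X=\mathbb P^1$, whose cohomology has no sign part. For $\gamma=u+v+(1,q^{-1})$ the graph contains an oriented triangle, $X=\C$, and $K=0$.

For $\mu=u-w$, the algorithm \eqref{eq:algorithm} gives $\sM(\mu)=\sL(\mu)+t^{-1}x^\beta\sL(0)$. Here $\sL(\mu)=1+x^u+x^{u+v}$ belongs to an atypical module of dimension $3$. For $\mu=2u-w$ it gives $\sM(\mu)=\sL(\mu)+t^{-2}x^\beta\sL(u)$, where
\[
\sL(\mu)=1+x^{2u}+x^{2u+2v}+(t+t^{-1})(x^u+x^{u+v}+x^{2u+v})+x^\beta(1+x^u+x^{u+v}).
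\]

\section{Super Yangians}\label{sec:yangian}
In this section we replace the multiplicative group by the additive group. Let $Q_{ij}=Q_{ji}$ be finite multisets in $\C\setminus\{0\}$, and put
\[
g_{ij}(z,w)=\prod_{c\in Q_{ij}}\frac{z-w+c}{z-w-c},\qquad\zeta_{ij}(z,w)=\prod_{c\in Q_{ij}}(z-w-c).
\]
The generators are $e_i(h)$ and $f_i(h)$ for $h\in\C[w]$, and the coefficients of one Laurent series $\phi_i(z)$ in $z^{-1}$ for each $i$. We impose \eqref{eq:rel1} and \eqref{eq:rel2}, where the right hand side of \eqref{eq:rel2} is now $\delta_{ij}$ times the coefficient of $z^{-1}$ in $hh'\phi_i$. These relations hold in a super Yangian, shifted or not, in its current presentation. The quiver $\Gamma$ has vertex set $I\times\C$, and one arrow $(j,b)\to(i,b-c)$ for each $c\in Q_{ij}$.

\begin{theorem}
Theorems~\ref{thm:A} and~\ref{thm:B} hold in this setting.
\end{theorem}
\begin{proof}
The identity \eqref{eq:ratio} still holds. In \S~\ref{sec:shuffle}, replace Laurent polynomials by polynomials, let $\oint$ be the coefficient of $z^{-1}$ at $\infty$, and use part (2) of Lemma~\ref{lem:residue} in place of part (1). In the proof of Proposition~\ref{prop:char}, use the coordinates $z_k=b_k+\xi_k$. All other arguments involve only $\Gamma$ and the signs $\epsilon_{ii}$.
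\end{proof}

\begin{corollary}
Let $\psi$ be a rational highest $\ell$-weight for the additive data $(p,Q_{ij})$. Let $\Lambda\subset\C$ be the subgroup generated by the $Q_{ij}$ and by the finite zeros and poles of the $\psi_i$. Choose $\hbar\in\C$ such that $b\mapsto e^{\hbar b}$ is injective on $\Lambda$. Let $\psi'$ be a rational highest $\ell$-weight for the multiplicative data $(p,e^{\hbar Q_{ij}})$ such that $\mu(\psi')$ is the image of $\mu(\psi)$. Then $\sL(\mu(\psi))$ and $\sL(\mu(\psi'))$ correspond under $(i,b)\mapsto(i,e^{\hbar b})$. In particular $\dim L(\psi)_\bn=\dim L(\psi')_\bn$ for all $\bn\in\N^I$, and one module is finite-dimensional if and only if the other is.
\end{corollary}
\begin{proof}
Stable points exist only if every vertex occurring in $\gamma$ can be reached in $\Gamma$ from a pole. So only the full subquivers on $I\times\Lambda$ and $I\times e^{\hbar\Lambda}$ contribute. The exponential map identifies these subquivers, and it preserves the signs $\epsilon_{ii}$.
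\end{proof}

\end{document}
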